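\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbf{R}}
\def\H{\mathbf{H}}
\def\eproof{\hfill$\square$\medskip}
\newtheorem{lemma}{Lemma}
\title{Orthospectrum Growth and the Residual Sets of Sphere Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the set left uncovered by any packing of discs in the plane has Hausdorff dimension at least $1.28$. Larman's bound of 1967 is $1.03$, and the conjectured optimum is the Apollonian value $1.3056\ldots$. In $\R^d$ we show that the largest possible codimension of such a set equals the optimal sphere packing density, up to a factor polynomial in $d$. These results give universal lower bounds for the growth of the orthospectrum of a hyperbolic manifold with geodesic boundary.
\end{abstract}

\section{Introduction}

Let $M$ be a compact hyperbolic $n$-manifold with non-empty totally geodesic boundary. Its {\em orthospectrum} $\{l_i\}$ lists the lengths of the geodesic arcs perpendicular to $\partial M$ at both ends. Bridgeman \cite{Bri} expressed the area of a surface as a sum of Rogers dilogarithms over the orthospectrum. Bridgeman and Kahn \cite{BK} found a sum giving the volume in every dimension, and Basmajian \cite{Bas} had earlier found one giving the volume of $\partial M$. We ask how many terms such an identity must have, that is, how slowly an orthospectrum can grow.

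For surfaces the exponential growth rate can be arbitrarily small. For $n\ge3$ the lifts of $\partial M$ cut off disjoint round balls at infinity, and the growth rate is the dimension of the set these balls leave uncovered. The question is thus part of a classical packing problem going back to Melzak \cite{Mel}. In the plane, the Apollonian packing is conjectured to be the most efficient of all disc packings. It leaves a set of dimension $1.3056\ldots$ (see \cite{McM}). The best bound we know of for arbitrary packings is Larman's $1.03$ \cite{Lar}, which by slicing gives $d-0.97$ in $\R^d$.

Let $\delta_d$ be the least dimension that a packing of balls in $\R^d$ can leave uncovered, and let $\Theta_d$ be the greatest density of a packing of equal balls. We prove
\begin{equation}\label{main}
\delta_2\ge 1.28,\qquad\qquad c\,\frac{\Theta_d}{\log d}\ \le\ d-\delta_d\ \le\ C\,d^{3/2}\,\Theta_d .
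\end{equation}
The first bound comes within $0.026$ of the conjecture, but does not prove it. The second reduces the high-dimensional problem, up to polynomial factors, to the sphere packing problem.

The proofs build a subsolution of an eigenvalue equation on hyperbolic space from the distances to the nearest planes. The link between positive eigenfunctions and Hausdorff measure is Sullivan's \cite{Sul87}. Comparison with tangent planes is the idea behind Miyamoto's volume bound \cite{Miy}. We make the comparison pointwise by controlling the sign of a mixed derivative, as in Slepian's inequality \cite{Sle}.

\section{Packings and Eigenfunctions}

Throughout $d\ge2$. A {\em packing} is a family $\{B_i\}$ of pairwise disjoint open Euclidean balls in $\R^d$, of arbitrary radii. Its {\em residual set} is $E=\R^d\setminus\bigcup B_i$. We define
$$\delta_d=\inf\ \dim_H(E\cap O),$$
where the infimum is over all packings and all open sets $O$ meeting $E$. This includes packings of a cube or of a curvilinear triangle. We write $\mathcal H^\delta$ for Hausdorff measure. The known bounds for $\Theta_d$ include \cite{KL}
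\begin{equation}\label{kl}
2^{-d}\le\Theta_d\le 2^{-(0.599+o(1))d}.
\end{equation}

We use the model $\H^{d+1}=\{(z,y):z\in\R^d,\ y>0\}$, with Laplacian
$$\Delta=y^2(\Delta_z+\partial_y^2)-(d-1)y\,\partial_y .$$
Given $\delta\in(d-1,d)$, put $\lambda=\delta(d-\delta)$. The equation $(\Delta+\lambda)f=0$ is satisfied by $y^{d-\delta}$ and by the kernels
\begin{equation}\label{kernel}
\left(\frac{y}{|z-\zeta|^2+y^2}\right)^{\delta},\qquad \zeta\in\R^d .
\end{equation}
We call a continuous function $u\ge0$ a {\em subsolution} if every point $x$ with $u(x)>0$ has a {\em lower support}. This means a $C^2$ function $\varphi$ defined near $x$ with
$$\varphi\le u,\qquad \varphi(x)=u(x),\qquad (\Delta+\lambda)\varphi(x)\ge0 .$$

A ball $B$ with centre $c$ and radius $r$ spans a half-space of $\H^{d+1}$. Put
$$s_B(z,y)=\frac{|z-c|^2+y^2-r^2}{2ry}.$$
This is the hyperbolic sine of the signed distance to the bounding plane, and it is negative in the half-space. It is a linear function in the hyperboloid model, so
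\begin{equation}\label{linear}
\Delta s_B=(d+1)s_B,\qquad |\nabla s_B|^2=1+s_B^2 .
\end{equation}
For $g_B=(1+s_B^2)^{-\delta/2}$, equation (\ref{linear}) gives
\begin{equation}\label{super}
(\Delta+\lambda)g_B=-\frac{\delta(\delta+1-d)}{1+s_B^2}\,g_B<0,\qquad |\nabla g_B|\le\delta g_B .
\end{equation}

\section{Statement of Results}

{\bf Main Theorem.} {\em Let $E$ be the residual set of a packing of discs in the plane, and let $O$ be an open set meeting $E$. Then
$$\mathcal H^{1.28}(E\cap O)>0 .$$
In particular $\delta_2\ge1.28$.}

\medskip\noindent
{\bf Asymptotic Theorem.} {\em There are absolute constants $c,C>0$ such that for all $d\ge2$
$$c\,\frac{\Theta_d}{\log d}\le d-\delta_d\le C\,d^{3/2}\,\Theta_d .$$
In particular $2^{-(1+o(1))d}\le d-\delta_d\le2^{-(0.599+o(1))d}$.}

\section{Orthospectrum Growth}

{\bf Orthospectrum Growth Theorem.} {\em Let $M$ be a compact hyperbolic $n$-manifold, $n\ge3$, with non-empty totally geodesic boundary. There is $c_M>0$ such that for all large $L$
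$$\#\{i:l_i\le L\}\ge c_M\,e^{hL}.$$
Here $h=1.28$ if $n=3$, and $h=n-1-Cn^{3/2}\Theta_{n-1}$ in general.}

\medskip\noindent
{\bf Proof:} Let $\Lambda$ be the limit set of $\pi_1(M)$. By Parkkonen and Paulin \cite{PP}, the count is asymptotic to a positive multiple of $e^{\delta(M)L}$, where $\delta(M)$ is the critical exponent. By Sullivan \cite{Sul79}, $\delta(M)=\dim_H\Lambda$.

The complement of $\Lambda$ is a union of infinitely many disjoint round balls. Place $\infty$ in one of them, and let $O$ be the complement of its closure. The other balls form a packing with $E\cap O=\Lambda\cap O\ne\emptyset$. So $\delta(M)\ge\delta_{n-1}$. \eproof

The terms of Basmajian's identity are comparable to $e^{-(n-1)l_i}$ for large $l_i$. Its remainder after length $L$ is therefore comparable to $e^{-(n-1-\delta(M))L}$. By the theorem, the rate in this exponent is at most $0.72$ for $n=3$. It is exponentially small in $n$, uniformly over all $M$.

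\section{Distances to Disjoint Planes}

Fix a packing and write $s_i=s_{B_i}$. Seen from $x\in\H^{d+1}$, the ball $B_i$ is a cap of the visual sphere. The cap is centred in the direction $-\nabla s_i$, and its angular radius $\theta_i$ satisfies
$$\cot\theta_i=s_i(x).$$
The caps are disjoint, so on a compact set only finitely many $s_i$ fall below any given bound. Hence the ordered values $s_{(1)}\le s_{(2)}\le\cdots$ are continuous functions of $x$. We put
$$\nu(a)=\sqrt{1+a^2}-a,\qquad a_*=1/\sqrt3 .$$
Note that $a\le\nu(a)$ exactly when $a\le a_*$, and that $\nu'(a_*)=-1/2$.

\begin{lemma}\label{caps}
For distinct $i,j,k$ the following hold at every point.
\begin{enumerate}
\item[(i)] $s_i+s_j>0$ and $\langle\nabla s_i,\nabla s_j\rangle\le s_is_j-1$.
\item[(ii)] If $s_j\le s_k$, then $s_k\ge\nu(s_i)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} Two Euclidean balls are never complementary, so $\theta_i+\theta_j<\pi$. This gives $s_i+s_j>0$. The centres of the two caps are at angle at least $\theta_i+\theta_j$, and $|\nabla s_i|=1/\sin\theta_i$. Therefore
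$$\langle\nabla s_i,\nabla s_j\rangle\le\frac{\cos(\theta_i+\theta_j)}{\sin\theta_i\sin\theta_j}=s_is_j-1 .$$
A spherical triangle has perimeter at most $2\pi$, so $\theta_i+\theta_j+\theta_k\le\pi$. If $\theta_k\le\theta_j$, then $\theta_k\le(\pi-\theta_i)/2$, and so $s_k\ge\tan(\theta_i/2)=\nu(s_i)$. \eproof

\begin{lemma}\label{deep}
Every $e\in E$ is the limit of points $x\in\H^{d+1}$ with $s_{(1)}(x)\ge a_*$.
\end{lemma}

\noindent{\bf Proof:} Let $N$ be the open half-space spanned by a ball $U$ centred at $e$. Suppose that $s_{(1)}<a_*$ on $N$. By Lemma \ref{caps}(ii), the minimum $s_{(1)}$ is not attained by three indices at any point of $N$.

Suppose it is attained by two indices $i,j$ somewhere in $N$. The set $\{s_i=s_j\}$ is a hyperbolic plane, so its intersection $F$ with $N$ is connected. The subset of $F$ where $s_{(1)}=s_i$ is closed. It is also open, since no third index attains the minimum. Thus $s_i<a_*$ on all of $F$.

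However, $F$ has infinitely many ideal points. As $s_i=s_j>0$ on $F$, none of them lies in $B_i$. Any that lies on $\partial B_i$ also lies on $\partial B_j$, so there is at most one such point. At the others $s_i\to\infty$, a contradiction.

So a single index $i$ attains the minimum throughout $N$. Since $e\notin B_i$, the ball $U$ contains a point outside $\overline{B_i}$. There $s_i\to\infty$, again a contradiction. As $U$ can be arbitrarily small, the lemma follows. \eproof

\section{A Criterion for Positive Measure}

\begin{lemma}\label{criterion}
Let $d-1<\delta<d$. Suppose that $u$ is a bounded subsolution and that, for some $c,C>0$,
\begin{enumerate}
\item[(a)] $u\le C|s_i|^{-\delta}$ wherever $s_i<0$;
\item[(b)] $u\ge c$ wherever $s_{(1)}\ge a_*$.
\end{enumerate}
Then $\mathcal H^\delta(E\cap O)>0$ for every open set $O$ meeting $E$.
\end{lemma}

\noindent{\bf Proof:} Suppose not. Choose $e\in E\cap O$ and a ball $U_0$ centred at $e$ with $\overline{U_0}\subset O$. Cover the compact set $E\cap\overline{U_0}$ by finitely many open balls $U_1,\dots,U_m$, with radii $r_j$ such that $\sum r_j^\delta$ is as small as we please. Let
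$$\Omega=\{s_{U_0}<0\}\cap\bigcap_{j=1}^m\{s_{U_j}>0\}.$$
With $K=\sup u$ and $\tau>0$, put
$$\psi=K\sum_{j=0}^m g_{U_j}+\tau y^{d-\delta}.$$
By (\ref{super}), $(\Delta+\lambda)\psi<0$. On the boundary of $\Omega$ in $\H^{d+1}$ some $g_{U_j}$ equals $1$, so $u\le\psi$ there.

The ideal boundary of $\Omega$ is a compact subset of $\bigcup B_i$. By (a), $u=O(y^\delta)$ near it. Since $\delta>d-\delta$, the ratio $u/\psi$ tends to $0$ there.

If $t=\sup_\Omega u/\psi$ exceeded $1$, it would therefore be attained at some $x\in\Omega$. For a lower support $\varphi$ at $x$, the function $\varphi-t\psi$ has a local maximum at $x$ with value $0$. This gives
$$(\Delta+\lambda)\varphi(x)\le t(\Delta+\lambda)\psi(x)<0,$$
which is impossible. Hence $u\le\psi$ on $\Omega$.

Fix a point $(z,y)$ with $s_{U_0}<0$. If $r_j<y/2$, then $s_{U_j}(z,y)\ge 3y/(8r_j)$, so $g_{U_j}(z,y)\le(3r_j/y)^\delta$. Letting $\tau\to0$ and $\sum r_j^\delta\to0$, we obtain $u\le Kg_{U_0}$ on $\{s_{U_0}<0\}$. Thus $u(x)\to0$ as $x\to e$. This contradicts (b) and Lemma \ref{deep}. \eproof

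\section{Proof of the Main Theorem}\label{proof}

In this section and the next, $d=2$ and
$$\delta=1.28,\quad \kappa=\delta-1=0.28,\quad \beta=\delta-\tfrac12=0.78,\quad \xi=\tfrac1{12},\quad \eta=\tfrac{11}{12}.$$
For $a+b>0$ define
$$k(a,b)=\frac{(a+b)^{\kappa}}{\big(1+(\eta a-\xi b)^2\big)^{\beta}},\qquad W(a,b)=k(a,b)+k(b,a),$$
and let $Z(a)=W(a,\nu(a))$.

\medskip\noindent
{\bf The tangent model.} Write $z=(x_1,v)$ and consider the tangent planes $v=0$ and $v=1$. Their $s$-functions are
$$a=v/y,\qquad b=(1-v)/y .$$
These satisfy (\ref{linear}) and $\langle\nabla a,\nabla b\rangle=ab-1$. They take every pair of values with $a+b>0$. In these coordinates
\begin{equation}\label{model}
W=y^\delta\big(\rho_1^{-2\beta}+\rho_2^{-2\beta}\big),\qquad \rho_j^2=(v-\xi_j)^2+y^2,
\end{equation}
where $\xi_1=\xi$ and $\xi_2=\eta$.

Up to a constant, (\ref{model}) is the integral of the kernel (\ref{kernel}) over the two lines $v=\xi$ and $v=\eta$. So $(\Delta+\lambda)W=0$, which says that
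$$(1+a^2)W_{aa}+(1+b^2)W_{bb}+2(ab-1)W_{ab}+3aW_a+3bW_b+\lambda W=0 .$$
For two discs of an arbitrary packing, the chain rule now gives
\begin{equation}\label{compare}
(\Delta+\lambda)\,W(s_i,s_j)=2\big(\langle\nabla s_i,\nabla s_j\rangle-s_is_j+1\big)\,W_{ab}(s_i,s_j).
\end{equation}
The bracket is non-positive by Lemma \ref{caps}(i). We need the following facts, which are proved in Section \ref{calc}.

\begin{lemma}\label{W}
Let $a\le a_*$.
\begin{enumerate}
\item[(i)] $W_{ab}(a,b)\le0$ whenever $a+b>0$ and $a\le b\le\nu(a)$.
\item[(ii)] $W_b(a,\nu(a))<0$.
\item[(iii)] $(1+a^2)Z''(a)+3aZ'(a)+\lambda Z(a)\ge0$.
\end{enumerate}
\end{lemma}

\noindent
{\bf The subsolution.} We may assume there are at least two discs, as otherwise $E\cap O$ has interior. For $a\le b$ with $a+b>0$ put
$$\Phi(a,b)=\begin{cases}W(a,b)& b\le\nu(a),\\ Z(a)& b\ge\nu(a),\ a\le a_*,\\ Z(a_*)& a\ge a_*.\end{cases}$$
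This function is positive and continuous. Define $u=\Phi(s_{(1)},s_{(2)})$. We find a lower support at an arbitrary point $x$, where we write $a=s_{(1)}(x)=s_i(x)$ and $b=s_{(2)}(x)=s_j(x)$.

\medskip
{\em Case 1: $b<\nu(a)$.} By Lemma \ref{caps}(ii), every other disc has $s_k(x)\ge\nu(a)>b$. Since $W$ is symmetric, $u=W(s_i,s_j)$ near $x$. This is a lower support by (\ref{compare}) and Lemma \ref{W}(i).

\medskip
{\em Case 2: $b\ge\nu(a)$ and $a<a_*$.} Here $b>a$, so $s_{(1)}=s_i$ near $x$. If $b>\nu(a)$, then $u=Z(s_i)$ near $x$. If $b=\nu(a)$, then Lemma \ref{W}(ii) gives $u\ge Z(s_i)$ near $x$, with equality at $x$. In both cases $Z(s_i)$ is a lower support, by (\ref{linear}) and Lemma \ref{W}(iii).

\medskip
{\em Case 3: $a\ge a_*$.} We claim that the constant $Z(a_*)$ is a lower support. This is clear if $a>a_*$, so let $a=a_*$. By symmetry $W_a=W_b$ at $(a_*,a_*)$. Hence
$$Z'(a_*)=(1+\nu'(a_*))\,W_b(a_*,a_*)<0 .$$
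So $Z(a')\ge Z(a_*)$ for $a'$ slightly less than $a_*$. For such $a'$ and for $a'\le b'\le\nu(a')$, the point $(a',b')$ is close to $(a_*,a_*)$, where $W_b<0$. Therefore $W(a',b')\ge Z(a')$. Thus $u\ge Z(a_*)$ near $x$, as claimed.

\medskip
So $u$ is a subsolution, and it satisfies condition (b) of Lemma \ref{criterion}. It remains to bound $u$ from above.

In the tangent model, the region $a\le b\le\nu(a)$ is
$$v\le\tfrac12,\qquad v^2+y^2\ge1 .$$
There $\rho_2\ge\rho_1\ge 11/12$, so (\ref{model}) gives
$$W\le 2\,(y/\rho_1)^\delta\,\rho_1^{-\kappa}\le3\,(y/\rho_1)^\delta .$$
We always have $y/\rho_1\le1$, and if $a<0$ then $y/\rho_1\le y/|v|=1/|a|$. Every value $\Phi(a,b)$ is a value of $W$ in this region, with the same $a$ if $a<0$. So $u\le3$, and condition (a) holds. Lemma \ref{criterion} completes the proof. \eproof

\section{Calculation of the Derivatives of $W$}\label{calc}

We now prove Lemma \ref{W}.

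\medskip\noindent
{\bf Proof of (i):} Put $p=a+b$ and $\ell=\eta a-\xi b$, and let
$$q=\frac{p\ell}{1+\ell^2},\qquad w=\frac{p^2}{1+\ell^2}.$$
Differentiating $k=p^\kappa(1+\ell^2)^{-\beta}$ gives
$$-\frac{p^2k_{ab}}{k}=\kappa(1-\kappa)+2\beta\kappa(\eta-\xi)\,q+4\beta(\beta+1)\xi\eta\,q^2-2\beta\xi\eta\,w .$$
Suppose that $p^2\le1+a^2$. As $a=\ell+\xi p$, this reads $(1-\xi^2)w\le1+2\xi q$. Therefore
$$2\beta\xi\eta\,w\le\frac{2\beta\xi}{1+\xi}\,(1+2\xi q)=0.12+0.02\,q .$$
We have $\kappa(1-\kappa)=0.2016$, $\ 2\beta\kappa(\eta-\xi)=0.364$ and $4\beta(\beta+1)\xi\eta>0.42$. So
$$-\frac{p^2k_{ab}}{k}\ge0.0816+0.344\,q+0.42\,q^2 .$$
This quadratic is positive, because $0.344^2<0.12<4\cdot0.0816\cdot0.42$.

In the region of (i) we have $p^2\le1+a^2\le1+b^2$. So the estimate applies both to $k(a,b)$ and to $k(b,a)$. \eproof

For (ii) and (iii) we use the tangent model. The curve $b=\nu(a)$, $a\le a_*$, is the arc
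$$v^2+y^2=1,\qquad -1<v\le\tfrac12 .$$
Let $R=v\partial_v+y\partial_y$. Then $Ra=0$ and $Rb=-1/y$, so $W_b=-y\,RW$. Put
$$k_j=y^\delta\rho_j^{-2\beta},\qquad P_j=\frac{v^2+y^2-\xi_j^2}{\rho_j^2},\qquad Q_j=\frac{v^2+y^2+\xi_j^2}{\rho_j^2}.$$
From $R\rho_j^2=(1+P_j)\rho_j^2$ we get $RP_j=Q_j-P_j^2$, and then
\begin{align}
Rk_j&=\tfrac12\,(1-2\beta P_j)\,k_j,\label{R1}\\
(R^2-R)k_j&=\big(\beta(\beta+1)P_j^2-\beta Q_j-\tfrac14\big)\,k_j.\label{R2}
\end{align}
On the arc,
$$\rho_1^2=\frac{145-24v}{144},\qquad \rho_2^2=\frac{265-264v}{144},$$
$$P_1=\frac{143}{145-24v},\qquad P_2=\frac{23}{265-264v}.$$

\medskip\noindent
{\bf Proof of (ii):} We must show that $RW>0$ on the arc. By (\ref{R1}), this is equivalent to the positivity on $(-1,\frac12]$ of
$$\Gamma(v)=\log\frac{229.12-264v}{78.08+24v}+1.78\log\frac{145-24v}{265-264v}.$$
Its derivative is
$$\Gamma'(v)=\frac{469.92}{265-264v}-\frac{264}{229.12-264v}-\frac{24}{78.08+24v}-\frac{42.72}{145-24v}.$$
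The residues of this rational function sum to zero. Its numerator therefore has degree at most two. Evaluating,
$$\Gamma'(-0.1)=-0.0275\ldots,\qquad \Gamma'(0)=0.0190\ldots,\qquad \Gamma'(\tfrac12)=0.227\ldots .$$
Also $\Gamma'\to-\infty$ as $v$ increases to $229.12/264$. So one zero $v_0$ of $\Gamma'$ lies in $(-0.1,0)$ and the other exceeds $\frac12$. The minimum of $\Gamma$ on $[-1,\frac12]$ is thus at $v_0$.

Next,
\begin{align*}
\Gamma''(v)={}&264^2\left(\frac{1.78}{(265-264v)^2}-\frac1{(229.12-264v)^2}\right)\\
&+24^2\left(\frac1{(78.08+24v)^2}-\frac{1.78}{(145-24v)^2}\right).
\end{align*}
Both brackets are positive on $[-1,0]$, since $(265/229.12)^2<1.78<(145/78.08)^2$. So $\Gamma$ is convex there. As $\Gamma(0)=0.00317\ldots$, we conclude that
$$\Gamma(v_0)\ge\Gamma(0)+v_0\Gamma'(0)>0.0031-0.1\cdot0.02>0 .$$
\eproof

\noindent
{\bf Proof of (iii):} Let $\vartheta$ be the polar angle in the $(v,y)$ half-plane. On functions of $(v,y)$, the Laplacian is $\sin^2\vartheta\,(R^2-R)$ plus an operator in $\vartheta$ alone.

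The function $Z(v/y)$ depends only on $\vartheta$ and agrees with $W$ on the arc. Since $(\Delta+\lambda)W=0$, on the arc we have
$$(1+a^2)Z''+3aZ'+\lambda Z=(\Delta+\lambda)Z(v/y)=-\sin^2\vartheta\,(R^2-R)W .$$
By (ii), $RW>0$ there. It therefore suffices to find, at each point of the arc, a number $m\ge0$ with $(R^2-R)k_j+2mRk_j\le0$ for $j=1,2$. By (\ref{R1}) and (\ref{R2}), the condition is
$$T_j:=1.3884\,P_j^2-0.78\,Q_j-1.56\,mP_j+m-0.25\le0 .$$
We use $Q_1\ge P_1$ and $Q_2=\frac{265}{23}P_2\ge11.5\,P_2$. This gives the following bounds, with $P=P_j$.
$$\begin{array}{c|c|c|c|l}
\text{range of }v& m& j&\text{range of }P&\text{upper bound for }T_j\\ \hline
(-1,0]&0.65&1&[0.84,\ 1]&1.3884P^2-1.794P+0.4\\
(-1,0]&0.65&2&[0.043,\ 0.087]&1.3884P^2-9.984P+0.4\\
{[0,\frac12]}&1&1&[0.98,\ 1.08]&1.3884P^2-2.34P+0.75\\
{[0,\frac12]}&1&2&[0.086,\ 0.18]&1.3884P^2-10.53P+0.75
\end{array}$$
Each quadratic is convex and is negative at both ends of its range. So $T_j<0$ throughout. \eproof

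\section{Asymptotic Behavior}

In this section we prove the Asymptotic Theorem. The letter $C$ denotes absolute constants. Let $V_d$ be the volume of the unit ball of $\R^d$, so that $|S^d|/V_d\le C\sqrt d$. Let $N(\sigma)$ be the largest number of points on the unit sphere $S^d$ with pairwise Euclidean distances at least $2\sigma$.

\begin{lemma}\label{codes}
For $0<\sigma\le\sqrt3/2$, and for $\sigma_0=d^{-3}$, we have
$$\sigma^dN(\sigma)\le C\sqrt d\,(\sqrt3/2)^d,\qquad \sigma_0^dN(\sigma_0)\le C_0\sqrt d\,\Theta_d ,$$
where $C_0$ is an absolute constant.
\end{lemma}

\noindent{\bf Proof:} Three points with pairwise distances at least $2\sigma$ cannot lie in an open ball of radius $2\sigma/\sqrt3$. An open cap of angular radius $\phi=\arcsin(2\sigma/\sqrt3)$ lies in such a ball. So the caps of radius $\phi$ about our points cover $S^d$ at most twice. Each has volume at least $V_d\sin^d\phi$, by orthogonal projection. This gives the first bound.

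For the second bound, let $A\subset S^d$ be the part of a hemisphere that projects onto the central cube of side $L=d^{-3/2}$. Then $|A|\ge L^d$, and the projection shortens chords of $A$ by a factor of at most $1+d^{-2}$. The points in $A$ therefore project to the centres of disjoint balls of radius $r=\sigma_0/(1+d^{-2})$. These balls lie in a cube of side $L+2r$, and this cube tiles $\R^d$. So the number of points in $A$ is at most
$$\frac{\Theta_d(L+2r)^d}{V_d\,r^d}\le\frac{C\,\Theta_dL^d}{V_d\,\sigma_0^d}.$$
Averaging over rotations of $A$, we see that this quantity is at least $N(\sigma_0)L^d/|S^d|$. \eproof

\noindent
{\bf The upper bound for $d-\delta_d$.} We may assume that $d$ is large, since bounded $d$ is absorbed in the constant. Put
$$\epsilon=32\,C_0\,d^{3/2}\Theta_d,\qquad \delta=d-\epsilon,\qquad \gamma=\sigma_0^\delta .$$
By (\ref{kl}), $\epsilon$ is exponentially small. So $\epsilon<1$ and $\sigma_0^{-\epsilon}\le2$.

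Choose a smooth convex function $\chi$ with $\chi=0$ on $[0,\gamma]$, with $\chi'=2$ on $[2\gamma,\infty)$, and with $\chi''\le4/\gamma$. Then $\chi(1)\ge1$ and $\chi(g)\le g\chi'(g)\le2g$.

Given a packing, write $g_i=g_{B_i}=\sin^\delta\theta_i$. Define
$$u=\max\Big(0,\ 1-\sum_i\chi(g_i)\Big)\quad\text{where all } s_i\ge0,$$
and $u=0$ elsewhere. The sum is locally finite. The function $u$ is continuous, because $g_i=1$ where $s_i=0$. It is bounded, and it satisfies condition (a) of Lemma \ref{criterion}.

By (\ref{super}) and the convexity of $\chi$,
\begin{align*}
(\Delta+\lambda)\chi(g_i)&=\chi'(g_i)\,(\Delta+\lambda)g_i+\lambda\big(\chi(g_i)-g_i\chi'(g_i)\big)+\chi''(g_i)|\nabla g_i|^2\\
&\le\chi''(g_i)\,\delta^2g_i^2\ \le\ 16\,\delta^2\gamma .
\end{align*}
The left side vanishes unless $\sin\theta_i\ge\sigma_0$. Where $u>0$, every $\theta_i$ is less than $\pi/2$, so there are at most $N(\sigma_0)$ such indices. Lemma \ref{codes} then gives
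$$(\Delta+\lambda)u\ge\delta\epsilon-16\,\delta^2\sigma_0^{-\epsilon}\,C_0\sqrt d\,\Theta_d\ge0 .$$
So $u$ is a subsolution.

Now consider a point with $s_{(1)}\ge a_*$, so that every $\theta_i\le\pi/3$. Cover $[\sigma_0,\sqrt3/2]$ by at most $3d\log d+1$ intervals $[\sigma,e^{1/d}\sigma]$ with $\sigma_0\le\sigma\le\sqrt3/2$. The indices with $\sin\theta_i$ in one such interval contribute to $\sum\chi(g_i)$ at most
$$2e\,\sigma^\delta N(\sigma)\le C\sqrt d\,(\sqrt3/2)^d .$$
For large $d$ the total is at most $\frac12$, which is condition (b). By Lemma \ref{criterion}, $\delta_d\ge d-\epsilon$. \eproof

\noindent
{\bf The lower bound for $d-\delta_d$.} Let $r=1/(4d)$. We have $(1-2r)^d>\frac12$. Averaging over translates of a nearly optimal packing, we find disjoint balls of radius $r$ in the unit cube with total volume $\mu\ge\Theta_d/2$.

Put $K=1024\,d^5$, and call the cubes of the grid of side $K^{-m}$ the cubes of {\em level} $m$. A closed grid cube in the unit cube is {\em free} if it misses the closed balls. Let $\mathcal Q$ be the set of maximal free cubes. These have disjoint interiors, and they cover the complement of the closed balls.

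The cubes of $\mathcal Q$ of level $1$ have total volume at most $1-\mu$. A cube of $\mathcal Q$ of level $m\ge2$ lies outside the balls and within distance $\sqrt d\,K^{1-m}$ of one of them. These cubes therefore have total volume at most
$$\mu\big((1+4d^{3/2}K^{1-m})^d-1\big)\le8\mu\,d^{5/2}K^{1-m}.$$
Let $\epsilon=\mu/(2\log K)$, which is less than $\frac12$. Then
\begin{align*}
\sum_{Q\in\mathcal Q}\operatorname{side}(Q)^{d-\epsilon}&\le K^\epsilon\Big(1-\mu+8\mu\,d^{5/2}\sum_{m\ge2}K^{-(m-1)/2}\Big)\\
&\le e^{\mu/2}\,(1-\mu/2)\ \le\ 1 .
\end{align*}

Place a scaled copy of the same balls in each cube of $\mathcal Q$, and repeat indefinitely. This defines a packing. A residual point of the unit cube either lies on one of countably many spheres, or lies in a cube of every generation.

The spheres have dimension $d-1$. In each generation $\sum\operatorname{side}(Q)^{d-\epsilon}\le1$, and the sides tend to zero. So the residual set in the unit cube has dimension at most $d-\epsilon$. Hence
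$$d-\delta_d\ge\frac{\Theta_d}{4\log(1024\,d^5)} .$$
\eproof

\end{document}
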